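\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Zh}{\hat{\mathbb Z}}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\kb}{\bar k}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Spec}{Spec}

\title{Tame anabelian geometry of varieties over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

Grothendieck \cite{Gr} predicted that a smooth variety has a basis of open sets which can be recovered from their fundamental groups. Schmidt and Stix \cite{SS} proved this over finitely generated fields of characteristic zero. They also showed that smooth subvarieties of products of hyperbolic curves can be recovered from their \'etale homotopy types. In positive characteristic, reconstruction from the \emph{tame} fundamental group is known for hyperbolic curves \cite{Ta,St,Mo} and their configuration spaces \cite{HST}.

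We prove both reconstruction statements for the tame topology over finite fields, in every dimension and without resolution of singularities (Theorems \ref{main} and \ref{basis}). The varieties are recovered up to universal homeomorphism, which is the best possible. The neighbourhoods used in characteristic zero have to be replaced by new ones, since infinitely many of them can share one tame fundamental group (Theorem \ref{counter}). We do not treat infinite base fields, and we do not classify all isomorphisms between the fundamental groups (see Remark \ref{limits}).

\section{Tame covers and Frobenius elements}

We fix a finite field $k$ with $q$ elements and characteristic $p$, an algebraic closure $\kb$ and a prime $\ell\ne p$. Let $k_m$ be the extension of degree $m$. We identify $G_k$ with $\Zh$ by means of the $q$-th power map $F$. A \emph{variety} over $k$ is a smooth, separated, geometrically connected $k$-scheme of finite type, and a \emph{curve} is a variety of dimension one. We write $\bar X=X_{\kb}$ and $H^i(X)=H^i_{\mathrm{et}}(\bar X,\Ql)$. The smooth compactification of a curve $C$ is denoted by $C^+$.

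Tame covers are taken relative to $k$, in the sense of \cite{HS} and \cite[\S2]{Sch}. A finite \'etale cover is tame if and only if its pull-back to every curve is tamely ramified at infinity \cite[Proposition 3.4]{Sch}. In the presence of a smooth compactification with normal crossing boundary, this means that it is tamely ramified along the boundary \cite[Theorem 4.4]{KS}. Tame covers are stable under composition and base change, and Galois covers of degree prime to $p$ are tame.

Let $\tilde X\to\bar X\to X$ be a universal tame cover and let $\Pi_X$ be its Galois group, the tame fundamental group of $X$. There is an exact sequence
\[
1\longrightarrow\Delta_X\longrightarrow\Pi_X\stackrel{\deg}{\longrightarrow}\Zh\longrightarrow1,
\]
and $H^1(X)=H^1(\Delta_X,\Ql)$. A homomorphism \emph{over $G_k$} is a continuous homomorphism which preserves $\deg$. An open subgroup $H$ with $\deg H=m\Zh$ defines a variety $X_H$ over $k_m$.

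The set $X(\kb)$ is the quotient of the set of closed points of $\tilde X$ by $\Delta_X$, and $g\in\Pi_X$ acts on it as $F^{\deg g}$. We say that $g$ has \emph{positive degree} if $\deg g$ is a positive integer. Such an element is a \emph{Frobenius element at} $x\in X(\kb)$ if it fixes a closed point of $\tilde X$ above $x$. Frobenius elements of degree $m$ at $x$ exist if and only if $x\in X(k_m)$, and then they form one $\Delta_X$-conjugacy class.

A $k$-morphism $f\colon X\to Y$ lifts to a $\kb$-morphism $\tilde X\to\tilde Y$. We always choose such a lift and denote the resulting homomorphism by $f_*$. It will be necessary to consider lifts which are not $\kb$-linear as well.

\begin{definition}
A homomorphism $\rho\colon\Pi_X\to\Pi_Y$ over $G_k$ is \emph{geometric} if there is a $\rho$-equivariant $k$-morphism $\tilde h\colon\tilde X\to\tilde Y$.
\end{definition}

Such an $\tilde h$ descends to a $k$-morphism $h\colon X\to Y$, and $\tilde h^*$ acts on $\kb$ as $F^{-\nu}$ for some $\nu\in\Zh$. We then say that $\rho$ is \emph{of type $(h,\nu)$}. In this case
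\begin{equation}\label{frob}
g\text{ is Frobenius at }x\quad\Longrightarrow\quad\rho(g)\text{ is Frobenius at }F^\nu h(x).
\end{equation}

A curve $C$ is \emph{hyperbolic} if $\chi(\bar C)<0$, or equivalently, if $\Delta_C$ is non-abelian. A hyperbolic curve has tame covers of genus at least two. We will use the following theorem, due to Tamagawa \cite{Ta} for affine curves and to Mochizuki \cite{Mo} for proper curves. The formulation is that of \cite[Theorem A]{ST}.

\begin{theorem}[Tamagawa, Mochizuki]\label{TM}
Let $C$ and $D$ be hyperbolic curves over finite fields. Every isomorphism $\Pi_D\to\Pi_C$ of profinite groups is induced by a unique equivariant isomorphism of schemes $\tilde D\to\tilde C$.
\end{theorem}

If the curves are defined over extensions of $k$, then composition with a power of the absolute Frobenius turns this isomorphism into an equivariant $k$-morphism.

\begin{lemma}\label{fixed}
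Let $C$ be a hyperbolic curve. An element $g\in\Pi_C$ of positive degree fixes at most one closed point of $\tilde C$.
\end{lemma}

\begin{proof}
Let $m=\deg g$ and suppose that there are two fixed points. Choose an open subgroup $N\subset\Delta_C$, normal in $\Pi_C$, such that $\tilde C/N$ has positive genus and the two points have distinct images in it. The subgroup $N\overline{\langle g\rangle}$ defines a curve $C'$ over $k_m$ with two rational points $c_1\neq c_2$ which have a common Frobenius element. Let $J$ be the Jacobian of $C'^+$. The pull-back of the Lang isogeny along $c\mapsto[c-c_1]$ is an unramified cover with group $J(k_m)$, in which the Frobenius element at $c$ is $[c-c_1]$. Hence $[c_2-c_1]=0$, which is impossible in positive genus.
\end{proof}

\begin{lemma}\label{descent}
Let $C$ be a hyperbolic curve and $\rho\colon\Pi_X\to\Pi_C$ a homomorphism over $G_k$. If a $k$-morphism $\tilde h\colon\tilde X\to\tilde C$ is $\rho$-equivariant for an open subgroup $H\subset\Pi_X$, then it is $\rho$-equivariant for $\Pi_X$.
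\end{lemma}

\begin{proof}
We may assume that $H$ is normal. For $g\in\Pi_X$, the morphism $\tilde h'=\rho(g)^{-1}\tilde hg$ is again $H$-equivariant, and it acts on $\kb$ in the same way as $\tilde h$. Every closed point $\tilde x$ is fixed by some $s\in H$ of positive degree. Since $\rho(s)$ fixes $\tilde h(\tilde x)$ and $\tilde h'(\tilde x)$, these points coincide by Lemma \ref{fixed}. As $\tilde X$ and $\tilde C$ are limits of smooth $\kb$-schemes, we obtain $\tilde h=\tilde h'$.
\end{proof}

Therefore, when proving that a homomorphism to $\Pi_C$ is geometric, we may pass to open subgroups. In particular, we may enlarge $k$.

\section{Morphisms to hyperbolic curves}

In \cite{SS}, morphisms to curves are provided by Mochizuki's theorem on open homomorphisms over sub-$p$-adic fields. That theorem does not apply here. Our substitute is Proposition \ref{pencil}. Its complex counterparts are the fibration theorems of Siu, Beauville and Catanese, see \cite{Ca}.

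We call a profinite group $N$ \emph{$\ell$-finite} if $H^1(N',\Ql)$ has finite dimension for every open subgroup $N'$. This property passes to open subgroups and to quotients. The following lemma is a variant of the known elasticity of surface groups, cf.\ \cite[\S1]{MT}.

\begin{lemma}\label{elastic}
Let $C$ be a hyperbolic curve. An $\ell$-finite closed normal subgroup $M\subset\Delta_C$ of infinite index is trivial.
\end{lemma}

\begin{proof}
Suppose that $g\in M$ is not contained in the open normal subgroup $H$ of $\Delta_C$. Let $U\supset M$ be another open normal subgroup, and put $H'=H\cap U$ and $C'=\tilde C/H'$. Since $[g,H']\subset M\cap H'=M\cap H$, the rank of $g-1$ on $H^1(H',\Ql)$ is at most $\dim H^1(M\cap H,\Ql)$. This bound does not depend on $U$.

On the other hand, $C'\to C'/\langle g\rangle$ is a tame cover of some degree $e\ge2$. Hence the rank of $g-1$ is
\[
b_1(C')-b_1(C'/\langle g\rangle)=(1-e^{-1})\,(\Delta_C:H')\,|\chi(\bar C)|.
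\]
This is unbounded as $U$ varies, because $M$ has infinite index.
\end{proof}

\begin{lemma}\label{stein}
Let $X$ be a variety and $f\colon X\to B$ a dominant morphism to an integral, separated, one-dimensional $k$-scheme of finite type. Let $\Omega$ be the algebraic closure of $k(B)$ in the function field of $\tilde X$, and let $N\subset\Delta_X$ be the kernel of the action of $\Pi_X$ on $\Omega$.
\begin{enumerate}
\item[(i)] The group $N$ is $\ell$-finite.
\item[(ii)] There are an open subgroup $H\supset N$ of $\Pi_X$ and a factorization $X_H\to D\to B$ through a curve $D$ over the constant field of $X_H$, such that $\Omega$ is the function field of $\tilde D$ and $H/N=\Pi_D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $K=\Omega\cap k(X)$. Then $\Omega/K$ is Galois with group $Q=\Pi_X/N$. Since $X$ is normal, $f$ factors through the normalization of $B$ in $K$. Let $D_0$ be the image of $X$ in this curve.

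(i) The field $K$ is algebraically closed in $k(X)$. Hence $X\times_{D_0}\Spec K^{\mathrm{sep}}$ is normal and integral. The image of its \'etale fundamental group in $\Pi_X$ is the subgroup fixing
\[
k(\tilde X)\cap k(X)K^{\mathrm{sep}}=k(X)\Omega,
\]
which is $N$. The assertion follows from the finiteness of \'etale cohomology for schemes of finite type over $K^{\mathrm{sep}}$.

(ii) Let $d$ be a closed point of $D_0$. Choose a curve $E$ over a finite extension of $k$ and a morphism $E\to X$ such that $E\to D_0$ is dominant and has $d$ in its image. A lift $\tilde E\to\tilde X$, followed by the morphism to the normalization of $D_0$ in $\Omega$, gives a $K$-embedding $\Omega\subset k(\tilde E)$. The extension $k(E)/K$ is finite. Hence the inertia groups of $\Omega/K$ above the image of $E$ are finite, and they are trivial above almost all points. For the same reason, the wild inertia groups above all points of $D_0^+$ are finite.

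As $d$ was arbitrary, the inertia groups above $D_0$ and the wild inertia groups above $D_0^+\smallsetminus D_0$ form finitely many conjugacy classes of finite subgroups of $Q$. Let $H/N$ be an open normal subgroup of $Q$ which meets them trivially, and let $D$ be the normalization of $D_0$ in $\Omega^H$. Then $\Omega$ is a union of function fields of tame covers of $D$. Conversely, a connected tame cover of $D$ pulls back to a tame cover of $X_H$, so its function field embeds into $\Omega$.
\end{proof}

\begin{proposition}\label{pencil}
Let $X$ be a variety and $C$ a hyperbolic curve. Every homomorphism $\rho\colon\Pi_X\to\Pi_C$ over $G_k$ with open image and $\ell$-finite kernel is geometric.
\end{proposition}

\begin{proof}
By Lemma \ref{descent}, we may assume that $\rho$ is surjective and that $C^+$ has genus at least two, and we will enlarge $k$ without further mention. Let $N=\ker\rho$ and $b=\dim H^1(N,\Ql)$.

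\smallskip
We first construct a morphism to an abelian variety. Choose $e\geq 1$ with $\ell^{e-1}(\ell-1)>b$ and a geometrically connected \'etale cover $C'^+\to C^+$ with group $\Gamma=\Z/\ell^e$. Let $C'\to C$ be its restriction and $X'\to X$ the cover which corresponds to it under $\rho$. The $\Gamma\times G_k$-equivariant injection
\[
\rho^*\colon H^1(C')\longrightarrow H^1(X')
\]
has a cokernel of dimension at most $b$. Let $\tau\in\Gamma$ have order $\ell$. Since the $\ell^e$-th cyclotomic polynomial is irreducible over $\Ql$, the element $\tau$ acts trivially on this cokernel. By semisimplicity,
\begin{equation}\label{tau}
(\tau-1)H^1(X')=\rho^*\bigl((\tau-1)H^1(C')\bigr).
\end{equation}

Let $a\colon X'\to A$ be the Albanese morphism, universal for pointed morphisms to abelian varieties. It is well known that $a^*$ identifies $H^1(A)$ with the part of weight one of $H^1(X')$. (It is injective because $a(X')$ generates $A$. The dimensions agree by the Kummer sequence, since the divisor class group of a normal projective model of $\bar X'$ is an extension of a finitely generated group by $A^\vee(\kb)$.) Put
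\[
w=a\circ\tau-a\colon X'\longrightarrow A,\qquad V=(\tau-1)H^1(C'^+).
\]
The part of weight one of \eqref{tau} reads $w^*H^1(A)=\rho^*V$. By the Hurwitz formula $V\ne0$, so $w$ is not constant.

\smallskip
Next we show that the image of $w$ has dimension one. By de Jong's theorem \cite{dJ}, there are a smooth projective variety $Z$, a dense open $Z^\circ\subset Z$ and a dominant morphism $Z^\circ\to X'$. We claim that the composite
\[
\lambda\colon\Pi_{Z^\circ}\longrightarrow\Pi_{X'}\longrightarrow\Pi_{C'^+}
\]
factors through $\Pi_Z$. By purity of the branch locus, it suffices to show that the image $I$ of the inertia group of a prime divisor in $Z\smallsetminus Z^\circ$ is trivial. The group $I$ is procyclic of order prime to $p$. The decomposition group provides an element $g\in\Pi_{C'^+}$ of some positive degree $m$ which acts on $I$ as the $q^m$-th power map. Suppose that $I\ne1$. Choose an open subgroup $U\subset\Delta_{C'^+}$, normal in $\Pi_{C'^+}$, which does not contain $I$, and a prime $r$ dividing $(IU:U)$. The subgroup $IU\overline{\langle g\rangle}$ defines a proper curve over $k_m$. The image of $I$ in the $r$-adic Tate module of its Jacobian is non-zero, and the Frobenius acts on it with eigenvalue $q^m$. This contradicts Weil's theorem that the eigenvalues have absolute value $q^{m/2}$. The claim follows.

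The morphism $Z^\circ\to A$ induced by $w$ extends to $w_Z\colon Z\to A$. Since $H^1(Z)$ injects into $H^1(Z^\circ)$, the space $w_Z^*H^1(A)$ is the image of $V$ under the ring homomorphism
\[
\lambda^*\colon H^*(\Delta_{C'^+},\Ql)\longrightarrow H^*(Z).
\]
The source is $H^*(C'^+)$ and vanishes in degree four. As $H^4(A)=\bigwedge^4H^1(A)$, we obtain $w_Z^*(\theta^2)=0$ for an ample class $\theta$ on $A$. Hence no surface in $Z$ is generically finite over its image in $A$, and $B=w_Z(Z)$ has dimension one.

\smallskip
Now apply Lemma \ref{stein} to $w\colon X'\to B$, and denote the resulting objects by $N_w$, $H$ and $D$. The classes in $w^*H^1(A)$ vanish on $N_w$. Hence any non-zero element of $V$ is a homomorphism $\Delta_{C'}\to\Ql$ with infinite image which vanishes on $\rho(N_w)$. Lemma \ref{elastic} shows that $\rho(N_w)=1$. Therefore $\rho$ induces a homomorphism
\[
\bar\rho\colon\Pi_D=H/N_w\longrightarrow\Pi_C
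\]
with open image. In particular, $\Delta_D$ is non-abelian and $D$ is hyperbolic. The kernel $(N\cap H)/N_w$ of $\bar\rho$ is $\ell$-finite and has infinite index in $\Delta_D$. It is trivial by Lemma \ref{elastic}. Thus $\bar\rho$ is an isomorphism onto the tame fundamental group of a cover of $C$. Theorem \ref{TM} gives an $H$-equivariant $k$-morphism $\tilde X\to\tilde D\to\tilde C$, and Lemma \ref{descent} completes the proof.
\end{proof}

\begin{corollary}\label{maps}
Let $\gamma\colon\Pi_X\to\Pi_Y$ be an isomorphism over $G_k$ and $f\colon Y\to C$ a $k$-morphism to a hyperbolic curve. Then $f_*\gamma$ is geometric.
\end{corollary}

\begin{proof}
If $f$ is constant, then $f_*$ factors through $\deg$, and $f_*\gamma$ is induced by the constant morphism with the same value. Otherwise apply Lemma \ref{stein} to $f$. The curve $D$ dominates $C$, hence is hyperbolic, and $\tilde Y\to\tilde C$ factors through $\tilde D$. The surjection $\gamma^{-1}(H)\to\Pi_D$ is geometric by Proposition \ref{pencil}. We compose with $\tilde D\to\tilde C$ and use Lemma \ref{descent}.
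\end{proof}

\section{Partial Frobenius maps}

If we apply Corollary \ref{maps} to several morphisms, each of them comes with its own exponent $\nu\in\Zh$. In this section we replace these exponents by integers. Results of a similar kind, proved by model theory, appear in Zilber's work \cite{Zi} on a curve inside the group of points of its Jacobian.

\begin{lemma}\label{integer}
Let $\mu\in\Zh$. If the graph of $F^\mu\colon\kb^\times\to\kb^\times$ is not Zariski dense in $\Gm^2$, then $\mu\in\Z$.
\end{lemma}

\begin{proof}
The closure of the graph is a proper algebraic subgroup, so it lies in the kernel of a non-trivial character. This gives integers $(a,b)\ne(0,0)$ with $aq^\mu=b$ in $\prod_{r\ne p}\Z_r$. Hence $q^\mu$ is a rational number which is a unit at all primes $r\ne p$, that is, $q^\mu=\pm p^e$ with $e\in\Z$. Write $q=p^f$. Then the element $2f\mu-2e$ of $\Zh=\mathrm{Gal}(\kb/\mathbb F_p)$ acts trivially on $\kb$, so $f\mu=e$. Since $\Zh/\Z$ is torsion free, $\mu$ is an integer.
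\end{proof}

Let $C_1,\dots,C_r$ be curves over $k$ and $W=C_1\times\dots\times C_r$. For $\nu\in\Zh^r$ we denote by $F^\nu$ the bijection $(c_i)\mapsto(F^{\nu_i}c_i)$ of $W(\kb)$. For $\nu\in\Z^r$ it is a homeomorphism in the Zariski topology, and for $\nu\in\Z_{\ge0}^r$ it is induced by a $k$-morphism.

\begin{proposition}\label{partial}
Let $S\subset W(\kb)$ and $\nu\in\Zh^r$, and assume that both $S$ and $F^\nu S$ are constructible. Then there is an $n\in\Z_{\ge0}^r$ such that $F^nS=F^\nu S$ and such that $n_i=n_j$ whenever $\nu_i=\nu_j$.
\end{proposition}

\begin{proof}
Divide the indices into classes $I_a$ according to the value of $\nu_i$ in $\Zh/\Z$, and put $W_a=\prod_{i\in I_a}C_i$. A \emph{box} is a product of constructible sets $S_a\subset W_a(\kb)$. On each $W_a(\kb)$, the map $F^\nu$ is an integral partial Frobenius map followed by an element of $G_k$, hence a homeomorphism. Therefore the Boolean algebra $\mathcal B$ of constructible sets with constructible image under $F^\nu$ contains all boxes.

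We show by noetherian induction on its closure that every $S\in\mathcal B$ is a finite union of boxes. Let $Z$ be an irreducible component of maximal dimension $d$ of the closure of $S$. It suffices to show that $Z$ is a box, for then the induction hypothesis applies to $S\smallsetminus Z$ and $Z\smallsetminus S$.

Suppose that $Z$ is not a box. Call a set $J$ of indices independent if $Z$ dominates $C_J=\prod_{i\in J}C_i$. This is the matroid of algebraic independence. Since $Z$ is not the product of the closures of its images in the $W_a$, a union of bases of the sets $I_a$ is dependent. A minimal dependent subset of this union contains two indices $i,j$ from different classes. Removing $j$ and extending, we find a basis $J$ with $i\in J$, $j\notin J$ such that $(J\smallsetminus\{i\})\cup\{j\}$ is a basis as well.

Intersect $S$ with the fibre of $W\to C_{J\smallsetminus\{i\}}$ through a general point of $Z$. The fibre is a box, so the intersection belongs to $\mathcal B$. It has dimension one, because the base has dimension $d-1$. It has a component on which both the $i$-th and the $j$-th coordinate are non-constant. Project it to $C_i\times C_j$ and remove finitely many fibres of the two projections. We obtain an infinite constructible set $T$ on which both projections have finite fibres. The set $F^{(\nu_i,\nu_j)}T$ is constructible and has the same properties.

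We map both sets to $\A^2$ by non-constant functions in $k(C_i)$ and $k(C_j)$. This gives non-zero polynomials $P,Q\in k[x,y]$, whose zero loci have no horizontal or vertical components, with the following property: for almost all $y\in\kb$ there is an $x$ with
\[
P(x,y)=0=Q(F^{\nu_i}x,F^{\nu_j}y).
\]
The second equation is equivalent to $Q(x,F^{\nu_j-\nu_i}y)=0$. Hence the graph of $F^{\nu_j-\nu_i}$ lies, up to a finite set, in the projection of the one-dimensional set $\{P(x,y)=Q(x,y')=0\}$. Lemma \ref{integer} gives $\nu_j-\nu_i\in\Z$, a contradiction.

Now write $S$ as a finite union of boxes whose factors are all defined over $k_m$. Choose $n\in\Z^r_{\ge0}$ such that $n-\nu$ lies in $m\Zh^r$ and is constant on each $I_a$. Then $F^{n-\nu}$ preserves each of these boxes, and $n$ has the required properties.
\end{proof}

\section{Reconstruction from the tame homotopy type}

The tame homotopy type of a pointed variety $X$ is the Artin--Mazur homotopy type of the tame site $(X/k)_t$ of \cite{HS}, see \cite[\S5]{Sch}. We need two of its properties. Its fundamental group is $\Pi_X$ \cite[Theorem 5.1]{Sch}. Its cohomology with values in a finite $\Pi_X$-module of order prime to $p$ is the \'etale cohomology of $X$, by \cite[\S10]{AM} and \cite[Proposition 8.1]{HS}. An isomorphism of pointed tame homotopy types is \emph{over $G_k$} if the induced isomorphism of fundamental groups is.

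The following lemma uses Tamagawa's method of finding points by the trace formula \cite{Ta}, which was adapted to homotopy types in \cite{SS}.

\begin{lemma}\label{count}
Let $\gamma\colon\Pi_X\to\Pi_Y$ be induced by an isomorphism of tame homotopy types over $G_k$.
\begin{enumerate}
\item[(i)] For every open subgroup $H\subset\Pi_X$ with $\deg H=m\Zh$ we have
\[
q^{-m\dim X}\,\#X_H(k_m)=q^{-m\dim Y}\,\#Y_{\gamma H}(k_m).
\]
\item[(ii)] An element $g\in\Pi_X$ is a Frobenius element if and only if $\gamma(g)$ is.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $H_j=H\cap\deg^{-1}(j\Zh)$. Consider cohomology with values in the module of $\Z/\ell^n$-valued functions on $\Pi_X/H_j$, on which $H/H_j$ acts by automorphisms. Passing to the colimit over $j$ and the limit over $n$, we obtain isomorphisms $H^i(X_H)\cong H^i(Y_{\gamma H})$ of $G_{k_m}$-modules. By the trace formula and Poincar\'e duality, the two sides of the asserted equality are the alternating traces of $F^m$ on these modules.

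(ii) Let $\deg g=m$ be a positive integer. The set of closed points of $\tilde X$ fixed by $g$ is the inverse limit of the finite sets $X_H(k_m)$, where $H$ runs through the open subgroups with $g\in H$ and $\deg H=m\Zh$. It is non-empty if and only if all these sets are. Hence (ii) follows from (i).
\end{proof}

Note that a $k$-morphism of varieties $X\to Y$ which is bijective on $\kb$-points is a universal homeomorphism. Indeed, $k(X)/k(Y)$ is finite and purely inseparable. By Zariski's main theorem, $X$ is open in the normalization of $Y$ in $k(X)$, and it is equal to it by surjectivity.

\begin{theorem}[Reconstruction from the tame homotopy type]\label{main}
Let $Y$ be a variety which admits a locally closed immersion into a product of hyperbolic curves over $k$. Let $X$ be a variety whose tame homotopy type is isomorphic to that of\/ $Y$ over $G_k$. Then there is a surjective $k$-morphism
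\[
\Phi\colon X\longrightarrow Y,
\]
which is a universal homeomorphism if $\dim X\le\dim Y$.
\end{theorem}

\begin{proof}
Let $(f_i)\colon Y\to W=\prod C_i$ be the immersion and $\gamma$ the isomorphism of fundamental groups. By Corollary \ref{maps}, $f_{i*}\gamma$ is geometric, say of type $(h_i,\nu_i)$. Put $h=(h_i)\colon X\to W$ and
\[
\varphi=F^\nu\circ h\colon X(\kb)\longrightarrow W(\kb).
\]
Suppose that $g$ is a Frobenius element at $x$ and that $\gamma(g)$ is one at $y$. Then $f_{i*}\gamma(g)$ is a Frobenius element both at $F^{\nu_i}h_i(x)$ and at $f_i(y)$, by \eqref{frob}. Lemma \ref{fixed} shows that $\varphi(x)=y$. By Lemma \ref{count}(ii), we conclude that
\[
\varphi(X(k_m))=Y(k_m)\qquad\text{for all }m.
\]
In particular, $F^\nu$ maps the constructible set $h(X(\kb))$ onto $Y(\kb)$. By Proposition \ref{partial}, the same is true for $F^n$ with some $n\in\Z^r_{\ge0}$. As $X$ is reduced, $\Phi=F^n\circ h$ is a surjective morphism from $X$ to $Y$.

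If $\dim X\le\dim Y$, then the dimensions are equal, and Lemma \ref{count}(i) gives $\#X(k_m)=\#Y(k_m)$ for all $m$. Hence $\varphi$ is injective, and so are $h$ and $\Phi$ on $\kb$-points.
\end{proof}

\begin{corollary}
Let $X$ and $Y$ be varieties which admit locally closed immersions into products of hyperbolic curves. Their tame homotopy types are isomorphic over $G_k$ (for suitable base points) if and only if there is a universal homeomorphism $X\to Y$ over $k$.
\end{corollary}

\begin{proof}
Applying Theorem \ref{main} in both directions shows that $\dim X=\dim Y$, and hence one implication. The other one is the topological invariance of the tame site \cite[Proposition 3.1]{HS}.
\end{proof}

\begin{remark}\label{limits}
The dimension condition in Theorem \ref{main} reflects homotopy invariance: under resolution of singularities, $\A^1_Y\to Y$ induces isomorphisms on all tame homotopy groups \cite[Theorem 6.3]{Sch}.

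By construction, $(f_i\Phi)_*$ is conjugate to $f_{i*}\gamma$ for every $i$. But $\gamma$ itself need not be geometric. For example, let $Y=C\times C$ with $C$ hyperbolic, so that $\Pi_Y=\Pi_C\times_{G_k}\Pi_C$. Conjugation by $(1,g)$ acts on Frobenius classes as $F^{(0,\deg g)}$. This gives uncountably many outer automorphisms, whereas $Y$ has only countably many endomorphisms.
\end{remark}

\section{Anabelian neighbourhoods}

Higher homotopy entered the proof of Theorem \ref{main} only through the counting of points. We now introduce a class of varieties whose points can be described by units instead. The construction writes equations as chains of three-term relations, a device familiar from Mn\"ev's universality theorem.

Let $\T=\A^1\smallsetminus\{0,1\}$. For a variety $U$, an \emph{exceptional unit} is a non-constant $u\in\cO(\bar U)^\times$ such that $1-u$ is a unit as well. A \emph{pseudo-point} of $U$ is a homomorphism $\chi\colon\cO(\bar U)^\times\to\kb^\times$ which is the identity on $\kb^\times$ and satisfies $\chi(u)+\chi(1-u)=1$ for all exceptional units $u$. It then satisfies $\chi(a+b)=\chi(a)+\chi(b)$ whenever $a$, $b$ and $a+b$ are units.

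\begin{definition}
A variety $U$ is \emph{presented by units} if
\begin{enumerate}
\item[(a)] finitely many exceptional units define an immersion $\bar U\to\bar\T^r$, and
\item[(b)] every pseudo-point is the evaluation at a point of $U(\kb)$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{exist}
On a variety of dimension at least two, the affine open subsets which are presented by units form a basis of the Zariski topology.
\end{proposition}

\begin{proof}
Let $x$ be a closed point of an affine open subset $\Spec R$, and put $\bar R=R\otimes_k\kb$. Call an element of $\bar R$ \emph{good} if it is prime and does not vanish at any point above $x$. Let $M\subset\bar R$ be a finite-dimensional subspace which contains $1$ and generates the algebra $\bar R$. By Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jo}, there is a dense open subset $M^\circ\subset M$ consisting of good elements. We fix such $M$ and $M^\circ$, both stable under $G_k$.

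Choose a $G_k$-stable set $\{z_1,\dots,z_n\}\subset M^\circ$ which spans $M$, and finitely many units $e_l$ which generate $\bar R^\times/\kb^\times$. Choose finitely many generators of the ideal of polynomial relations between the $z_i$ and the $e_l$. Write each of them in the form
\begin{equation}\label{relation}
m_1+\dots+m_t=0,
\end{equation}
where the $m_j$ are monomials with coefficients in $\kb^\times$. Let $b_1,\dots,b_N$ be monomials in the $z_i$, with $b_i=z_i$ for $i\le n$, whose span contains all the $m_j$. For general non-zero constants $a_i,c_j\in\kb$, the following elements are good:
\[
z_i,\qquad z_i-a_i,\qquad s_j=c_1b_1+\dots+c_jb_j\quad(1\le j\le N),\qquad s_N+m_1+\dots+m_j,
\]
the last ones for every relation \eqref{relation} and all $j\le t$. Indeed, $z_i-a_i$ and the $s_j$ with $j\le n$ are general elements of affine subspaces of $M$ which meet $M^\circ$. The remaining sums are general elements of subspaces containing $M$, to which Bertini's theorem applies.

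Let $\Sigma$ be the finite set of these elements and their conjugates under $G_k$. Their common non-vanishing locus descends to an affine open neighbourhood $U$ of $x$. The $z_i/a_i$ are exceptional units on $U$ and generate $\bar R$, so (a) holds.

Let $\chi$ be a pseudo-point of $U$. Adding the terms of \eqref{relation} to $s_N$ one at a time gives
\[
\chi(s_N)=\chi(s_N)+\chi(m_1)+\dots+\chi(m_t).
\]
Hence the values $\chi(z_i),\chi(e_l)$ satisfy all relations and define a $\kb$-point $y$ of $\Spec R$. Thus $\chi$ agrees with the evaluation at $y$ on the $G_k$-stable monoid generated by $\bar R^\times$ and the $z_i$. Every element of $\Sigma$ is a sum of elements of this monoid whose partial sums all lie in $\Sigma$. Therefore $\chi(s)=s(y)$ for $s\in\Sigma$, and in particular $y\in U(\kb)$. Since the elements of $\Sigma$ are prime, $\cO(\bar U)^\times$ is generated by $\bar R^\times$ and $\Sigma$. This proves (b).
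\end{proof}

\begin{proposition}\label{rigid}
Let $U$ and $V$ be presented by units and let $\gamma\colon\Pi_U\to\Pi_V$ be an isomorphism over $G_k$. Then there is a universal homeomorphism $U\to V$ over $k$.
\end{proposition}

\begin{proof}
Kummer theory allows us to evaluate units at arbitrary elements $g\in\Pi_V$ of positive degree. Given $u\in\cO(\bar V)^\times$, choose $j$ such that $u$ is defined over $k_m$ with $m=j\deg g$. Choose $z\in\cO(\tilde V)$ with $z^{q^m-1}=u$, and put
\[
\chi_g(u)=g^j(z)/z\in k_m^\times.
\]
This does not depend on $j$ and $z$. The homomorphism $\chi_g$ is the identity on $\kb^\times$, and it does not change if $g$ is replaced by a positive power. If $g$ is a Frobenius element at $y$, then reduction modulo a fixed point shows that $\chi_g(u)=u(y)$. We use the same notation on $U$.

Let $u$ be an exceptional unit on $V$. Over its field of definition, it is a morphism to $\T$. By Corollary \ref{maps}, $u_*\gamma$ is geometric over this field, say of type $(h_u,\nu_u)$. Here $h_u$ and $1-h_u$ are units on $\bar U$, and we continue to write exponents with respect to $F$. Pulling back the roots of $t$ and $1-t$ along $\tilde h_u$, where $t$ is the coordinate of $\T$, we obtain
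\begin{equation}\label{kummer}
\chi_{\gamma g}(u)=F^{\nu_u}\chi_g(h_u),\qquad \chi_{\gamma g}(1-u)=F^{\nu_u}\chi_g(1-h_u)
\end{equation}
for all $g\in\Pi_U$ of positive degree.

Let $g$ be a Frobenius element at $x\in U(\kb)$. By \eqref{kummer}, $\chi_{\gamma g}$ is a pseudo-point. Hence it is the evaluation at a point $\varphi(x)\in V(\kb)$. By (a), this point is characterized by
\begin{equation}\label{phi}
u(\varphi(x))=F^{\nu_u}h_u(x)\qquad\text{for all exceptional units }u.
\end{equation}
Conjugating $g$ by an element of degree one shows that $\varphi$ commutes with $F$.

In the same way, $\gamma^{-1}$ defines a map $\varphi'\colon V(\kb)\to U(\kb)$. Let $g'$ be a Frobenius element at $\varphi(x)$, so that $\chi_{g'}=\chi_{\gamma g}$. For every exceptional unit $v$ on $U$, formula \eqref{kummer} for $\gamma^{-1}$ gives
\[
v(\varphi'\varphi(x))=\chi_{\gamma^{-1}g'}(v)=F^{\nu_v}\chi_{g'}(h_v)=F^{\nu_v}\chi_{\gamma g}(h_v)=\chi_g(v)=v(x).
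\]
Hence $\varphi'\varphi$ is the identity, and $\varphi$ is bijective by symmetry.

Choose a finite $G_k$-stable set $E$ of exceptional units which embeds $\bar V$ into $\bar\T^E$. Recall that $h_u$ is defined over the field of definition of $u$ and that $\varphi$ commutes with $G_k$. We may therefore keep $(h_u,\nu_u)$ for one $u$ in each orbit and redefine the other pairs by $h_{\sigma u}=\sigma h_u$ and $\nu_{\sigma u}=\nu_u$ for $\sigma\in G_k$. Then \eqref{phi} remains true. It says that $h=(h_u)\colon\bar U\to\bar\T^E$ is injective and that $F^\nu$ maps its image onto $V(\kb)$.

Proposition \ref{partial} gives an $n\in\Z^E_{\ge0}$, constant on $G_k$-orbits, such that $F^n\circ h$ is a bijective morphism $\bar U\to\bar V$. It pulls $u$ back to $h_u^{q^{n_u}}$. Hence it commutes with $G_k$ and descends to the required morphism.
\end{proof}

Propositions \ref{exist} and \ref{rigid}, together with Theorem \ref{TM} for the hyperbolic open subsets of a curve, imply

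\begin{theorem}[Anabelian neighbourhoods for the tame fundamental group]\label{basis}
There is a class $\mathcal A$ of affine varieties over $k$ with the following properties.
\begin{enumerate}
\item[(i)] Every point of every variety over $k$ has a basis of Zariski neighbourhoods which belong to $\mathcal A$.
\item[(ii)] For $U,V\in\mathcal A$, the groups $\Pi_U$ and $\Pi_V$ are isomorphic over $G_k$ if and only if there is a universal homeomorphism $U\to V$ over $k$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mathcal A$ consist of $\Spec k$, the affine hyperbolic curves, and the affine varieties of dimension at least two which are presented by units. It remains to show that the groups distinguish these three kinds. Only $\Spec k$ has trivial $\Delta$.

Suppose that $\gamma\colon\Pi_C\to\Pi_V$ is an isomorphism over $G_k$, with $C$ of the second kind and $V$ of the third. By (a), there is a dominant morphism $\bar V\to\bar\T^2$. The image of $\Delta_V$ in $\Delta_\T\times\Delta_\T$ is then open. Apply Lemma \ref{stein} to the first coordinate, after enlarging $k$. The resulting group $N$ is $\ell$-finite, normal and of infinite index in $\Delta_V$. It is non-trivial: otherwise the second coordinate would lie in $k(\tilde V)=k(V)\Omega$ together with all its $\ell$-power roots, so that it would be constant on the geometric generic fibre of the first. Hence $\gamma^{-1}(N)$ contradicts Lemma \ref{elastic}.
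\end{proof}

\section{Artin neighbourhoods with the same tame fundamental group}

A \emph{strongly hyperbolic Artin neighbourhood} is an iterated elementary fibration in hyperbolic curves in which every stage embeds into a product of hyperbolic curves \cite[\S6]{SS}. Over finitely generated fields of characteristic zero, these varieties are determined by their fundamental groups \cite[Corollary 1.6]{SS}. Carlson \cite{Car} extended this to all hyperbolic polycurves over sub-$p$-adic fields. The tame analogues of both statements fail already for surfaces. We compute the groups by the Hodge index argument of Nori \cite{No}.

\begin{theorem}\label{counter}
For every multiple $d\ge3$ of $p$, the surface
\[
X_d=\{(x,y)\in\T^2\mid x\ne y^d-y\}
\]
is a strongly hyperbolic Artin neighbourhood, and the functions $x$, $y$ and $x-y^d+y$ induce an isomorphism
\[
\Pi_{X_d}\cong\Pi_\T\times_{G_k}\Pi_\T\times_{G_k}\Pi_{\Gm}.
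\]
For $d\ne d'$ there is no universal homeomorphism $X_d\to X_{d'}$ over $k$.
\end{theorem}

\begin{proof}
The polynomial $y^d-y$ defines a finite \'etale morphism $\A^1\to\A^1$ and vanishes at $0$ and $1$. Hence $X_d$ is the complement in $\PP^1_\T$ of a divisor which is finite \'etale of degree $d+3$ over the $x$-line $\T$. This proves the first assertion. For sufficiently divisible $m$ we have
\[
\#X_d(k_m)=(q^m-2)^2-(q^m-2d),
\]
which proves the last one.

For the remaining assertion we work over $\kb$. Let $D\subset\PP^1\times\PP^1$ be the closure of the curve $x=y^d-y$, and let $I\subset\Delta_{X_d}$ be an inertia group of $D$. By purity and \cite[Theorem 4.4]{KS}, the quotient of $\Delta_{X_d}$ by the normal closure of $I$ is $\Delta_{\T^2}$. This group is $\Delta_\T\times\Delta_\T$ by the tame K\"unneth formula \cite[Th\'eor\`eme 5.1]{Or}. Moreover, $I$ maps isomorphically onto $\Delta_{\Gm}$, because $x-y^d+y$ vanishes to first order along $D$. It therefore suffices to show that $I$ is normal.

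The curve $D$ is smooth and $D^2=2d$. The boundary of $X_d$ has normal crossings except at three points. Two of them are the ordinary triple points $(0,0)$ and $(0,1)$, which are resolved by one blow-up each. The third is $(\infty,\infty)$, where $D$ is transversal to $y=\infty$ and has contact of order $d$ with $x=\infty$. It is resolved by $d$ blow-ups. We obtain a smooth compactification $S$ with strict normal crossing boundary, on which the strict transform $D'$ of $D$ satisfies
\[
D'^2=2d-2-d=d-2>0.
\]

Let $S'$ be the normalization of $S$ in a connected tame Galois cover of $X_d$ with group $G$. By Abhyankar's lemma, $S'$ is \'etale locally dominated by a Kummer cover of $S$. Hence the preimage of $D'$ is locally irreducible, and its irreducible components are disjoint. The pull-back of $D'$ is thus a sum of disjoint Cartier divisors with irreducible supports. They are permuted transitively by $G$, so each has positive self-intersection. By the Hodge index theorem on a resolution of the surface $S'$, there is only one of them. Hence the decomposition group of $D$ is all of $G$, and the image of $I$ in $G$ is normal. Since the cover was arbitrary, $I$ is normal.
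\end{proof}

\begin{remark}
The inequality $D'^2>0$ is caused by wild ramification: the map $y\mapsto y^d-y$ is branched only at infinity. By Theorem \ref{main}, the tame homotopy types of the surfaces $X_d$ are pairwise non-isomorphic over $G_k$. In particular, the homotopy type cannot be replaced by the fundamental group in that theorem.
\end{remark}

\end{document}
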